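# Unbounded Randomness Expansion with Two Devices

Claude

*Autonomous unpublished manuscript*

**Abstract.** In device-independent randomness expansion, a classical referee turns a short random seed into a long private random string by questioning untrusted quantum devices. Expansion by an unbounded factor was first achieved with eight isolated devices and then with four, and blind randomness expansion reduces the number to three. We show that two devices suffice, which is the minimum possible. From $m$ seed bits, our protocol produces any prescribed number of bits with error $2^{-\Omega(m)}$ against quantum side information. This order of the exponent is optimal. The protocol tolerates a constant level of noise and attains any rate below $\log_2(3/2)$ bits per entangled pair. The proof combines the block-by-block recycling of randomness used in sequential channel synthesis with a test for a non-projective measurement.

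## I. Introduction

Randomness expansion with untrusted devices was proposed by Colbeck [1]. A referee uses a random seed to run a Bell test on devices that cannot communicate. If they pass, he extracts from their answers more randomness than he spent. Pironio et al. [2] obtained quadratic expansion, and Vazirani and Vidick [3] obtained exponential expansion against a quantum adversary. These protocols use two devices, and their questions do not depend on earlier answers. Coudron, Vidick, and Yuen [4] showed that a broad class of noise-tolerant protocols of this kind cannot exceed doubly exponential expansion.

To go further, one can feed the output of one group of devices to another group as its seed [2], [5]. In this way Coudron and Yuen [6] achieved *unbounded* expansion, with eight devices and error $\exp(-\Omega(m^{1/3}))$ for an $m$-bit seed. Miller and Shi [7], using the equivalence lemma of Chung, Shi, and Wu [8], gave a noise-tolerant protocol with error $\exp(-\Omega(m^{\omega}))$ for a constant $\omega<1$. It uses four isolated devices, which in their terminology form two two-part devices. They later observed [9] that three would suffice given *blind* randomness expansion, in which one player's answers are certified to be unpredictable to the other. Blind expansion was established by Metger, Fawzi, Sutter, and Renner [10]; see also [11]. To our knowledge, the case of two devices has remained open. Its difficulty is that no device is ever idle, so new questions must be computed from the answers of the very devices that will be tested.

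In this paper we settle the two-device case. Our starting point is the sequential channel synthesis scheme of Yu and Anantharam [12]. They hash the transcript of one block and use the hash to synthesize the i.i.d. sequence that drives the next block. The hash is not fresh randomness. It is only nearly independent of what a particular observer has seen, and one-shot privacy amplification shows that this property is reproduced from block to block. We apply this idea twice, with each device acting as the observer for the other. The referee hashes the answers of the two devices separately, and the next seed is the inner product of the two hashes.

Three steps make this work.

1. We certify that a device's answers are unpredictable even given the *entire purification* of that device. This is stronger than blind randomness. Our test combines Mermin's game [13] with the method of Acín et al. [14] for certifying a non-projective measurement; see also [15]. What we add is a state-independent decomposition of the device's Kraus operators (Lemmas 1 and 2).
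2. A lemma from parallel repetition [16] then shows that the two hashes are as good as fresh inputs handed separately to the two devices.
3. The spectral bound for the inner product [17], [18] shows that questions computed from these two inputs are as good as fresh questions.

### A. Problem Formulation

Two devices, Alice and Bob, and an adversary, Eve, hold quantum systems $\mathsf A,\mathsf B,\mathsf E$ of arbitrary finite dimensions in an arbitrary joint state. The referee holds a seed $Z$, uniform on $\{0,1\}^m$ and independent of these systems. He has no other randomness.

An *$(m,N)$ protocol* consists of finitely many epochs. In each epoch the referee sends one classical question to each device, computed from $Z$ and the earlier answers. Each device applies a quantum instrument to its own system and returns the classical outcome. The instrument may depend on the epoch and on the question, and the device keeps its system as memory. An illegal answer is read as a fixed legal one. There is no other communication. The referee eventually aborts, or accepts and outputs $O\in\{0,1\}^N$.

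Let $\rho^{\rm acc}$ be the subnormalized final state on the event of acceptance. The *soundness error* of the protocol is

$$\sup\ \tfrac12\left\|\rho^{\rm acc}_{OZ\mathsf E}-2^{-N}I_O\otimes\rho^{\rm acc}_{Z\mathsf E}\right\|_1, \tag{1}$$

where the supremum is over all initial states and all instruments. Thus Eve is also given the seed at the end. The definitions for any other number of devices are the same.

We ask whether, for a fixed $m$ and every $N$, there is a protocol that has small soundness error and accepts honest devices with high probability.

### B. Notation

Logarithms are to base 2. We write $h(\cdot)$ for the binary entropy and $d(\cdot\|\cdot)$ for the binary relative entropy. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_1$ the trace norm. Identity tensor factors are often omitted. Vectors need not be normalized, and we use

$$\|\phi\phi^\dagger-\phi'\phi'^\dagger\|_1\le\|\phi-\phi'\|\,(\|\phi\|+\|\phi'\|). \tag{2}$$

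By enlarging $\mathsf E$, we assume that the initial state is pure. By adding ancillas to $\mathsf A$ and $\mathsf B$, we assume that every instrument is a unitary followed by a projective measurement. Each answer then has a single Kraus operator $K$, and $K^\dagger K$ is a projector.

Let $\psi$ be a vector in $\mathsf{ABE}$, and let $U\in\mathcal U$ be the outcome of a projective measurement $\{P_u\}$ on $\mathsf A$. We put

$$\Delta(U|\mathsf{BE})_\psi:=\sum_{u\in\mathcal U}\Big\|\operatorname{Tr}_{\mathsf A}(P_u\psi\psi^\dagger)-\frac1{|\mathcal U|}\operatorname{Tr}_{\mathsf A}(\psi\psi^\dagger)\Big\|_1 .$$

For a measurement on $\mathsf B$ we define $\Delta(\,\cdot\,|\mathsf{AE})_\psi$ in the same way.

## II. The Two-Device Case

We use the following test, in which one device is the *generator* and the other is the *checker*. The generator receives $x\in\{0,1,2,3\}$ and the checker receives $y\in\{1,2,3\}$. The checker answers $b\in\{\pm1\}$.

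- If $x\ne0$, the generator answers $a\in\{\pm1\}$. The devices lose if $x=y$ and $a\ne b$, or if $x\ne y$ and $a=b$.
- If $x=0$, the generator answers $a\in\{1,2,3\}$. The devices lose if $a=y$ and $b=-1$.

In the ideal strategy the devices share $(|00\rangle+|11\rangle)/\sqrt2$. On question $i\in\{1,2,3\}$, either device measures $\sigma_i=\cos(2\pi i/3)\sigma_z+\sin(2\pi i/3)\sigma_x$. On question $0$, the generator performs the trine measurement $\{(I+\sigma_a)/3\}_{a=1}^3$. The losing probability $p(x,y)$ is $1/4$ if $x\notin\{0,y\}$ and is $0$ otherwise. Its average over the twelve question pairs is $1/8$.

A general strategy has Hermitian unitaries $A_x,B_y$ for the binary questions, and Kraus operators $K_1,K_2,K_3$ with $\sum_aK_a^\dagger K_a=I$ for question $0$. Put $\bar A=\sum_xA_x$, $\bar B=\sum_yB_y$, and $D_i=A_i-B_i$. Under uniform questions, the losing probability is the expectation of

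$$\begin{aligned}\Lambda&=\frac1{24}\Big[\sum_i(I-A_iB_i)+\sum_{i\ne j}(I+A_iB_j)+\sum_aK_a^\dagger K_a(I-B_a)\Big]\\&=\frac I8+\frac1{24}\Big[\sum_iD_i^2+\bar A\bar B+\sum_aK_a^\dagger K_a(I-B_a)\Big].\end{aligned} \tag{3}$$

The next lemma splits the generator's space into a part on which no answer to question $0$ is likely, and a part that is penalized by the test.

**Lemma 1.** *For every $\lambda\in(2/3,1)$ there is $c_0\in(0,1)$ with the following property. For all $\{A_x\},\{K_a\}$ as above, there is a projector $\Pi$ on the generator's space such that:*

*1) $\|K_a\Pi\|^2\le\lambda$ for $a=1,2,3$.*

*2) $\Lambda\ge I/8+c_0(I-\Pi)$ for every choice of $\{B_y\}$.*

*Proof:* All implied constants in this proof are absolute. Put $A_a^\pm=(I\pm A_a)/2$, and define

$$S=\sum_g g^\dagger\Big(\bar A^2+\sum_aA_a^-K_a^\dagger K_aA_a^-\Big)g,$$

where $g$ runs over the words of length at most two in $A_1,A_2,A_3$, including the empty word.

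We first bound $S$ in terms of $\Lambda$. We have $4\bar A\bar B=(\bar A+\bar B)^2-(\sum_iD_i)^2$ and $(\sum_iD_i)^2\le3\sum_iD_i^2$. Hence (3) gives

$$\Lambda-\frac I8\ \ge\ \frac1{96}\Big[\sum_iD_i^2+(\bar A+\bar B)^2\Big]+\frac1{24}\sum_aK_a^\dagger K_a(I-B_a).$$

Take any vector $\psi$ and let $\epsilon^2=\langle\psi,(\Lambda-I/8)\psi\rangle$. The vectors $D_i\psi$, $(\bar A+\bar B)\psi$, and $K_a(I-B_a)\psi$ have norm $O(\epsilon)$. Therefore so do $\bar A\psi$ and $K_aA_a^-\psi$.

For a word $g$, let $\tilde g$ be the reversed word in the $B_i$. Then $\|g\psi-\tilde g\psi\|=O(\epsilon)$. Since $\tilde g$ is a unitary commuting with the generator's operators, $\bar Ag\psi$ and $K_aA_a^-g\psi$ also have norm $O(\epsilon)$. Thus, for an absolute constant $C_1$,

$$S\le C_1(\Lambda-I/8). \tag{4}$$

Next, let $v$ be a unit vector in the generator's space with $\langle v,Sv\rangle\le\epsilon^2\le1$. Write $\approx$ for equality up to $O(\epsilon)$. For all words $g$ of length at most two, we have $\bar Agv\approx0$ and $K_aA_a^-gv\approx0$. Let $u=A_1^+v$, so that $A_1u=u$. Applying the identity

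$$A_1A_2+A_2A_1+I=\bar A^2-\bar AA_3-A_3\bar A$$

to $u$ gives $A_1^+A_2u\approx-u/2$. The same holds with $A_3$ in place of $A_2$. Hence, for $j=2,3$,

$$A_1^+A_j^-u\approx\tfrac34u,\qquad K_1A_j^-u\approx K_1A_1^+A_j^-u\approx\tfrac34K_1u\approx\tfrac34K_1v .$$

We now compute one inner product in two ways. Since $(A_2^-+A_3^-)u\approx\frac32u$,

$$\langle A_2^-u,A_3^-u\rangle\approx\tfrac12\langle u,A_2^-u\rangle\approx\tfrac38\|u\|^2 .$$

Since $K_2A_2^-u\approx0$ and $K_3A_3^-u\approx0$,

$$\langle A_2^-u,A_3^-u\rangle=\sum_a\langle K_aA_2^-u,K_aA_3^-u\rangle\approx\tfrac9{16}\|K_1v\|^2 .$$

It follows that $\|K_1v\|^2\le2/3+C_2\epsilon$ for an absolute constant $C_2$. By symmetry the same holds for $K_2$ and $K_3$.

Choose $\epsilon\in(0,1]$ with $2/3+C_2\epsilon\le\lambda$, and let $\Pi$ be the spectral projector of $S$ for $[0,\epsilon^2]$. This gives Statement 1). Statement 2) follows from $I-\Pi\le S/\epsilon^2$ and (4). ∎

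Call the devices *$\delta$-honest* if, whenever they are asked a test pair $(x,y)$, they lose with probability at most $p(x,y)+\delta$, conditionally on the seed and all earlier answers. An example is the ideal strategy applied to independent noisy pairs, one per epoch, each within trace distance $\delta$ of the ideal pair.

Our main result is the following theorem, which is proved in Appendix A.

**Theorem 1.** *For every $R\in(0,\log\frac32)$ there are constants $\delta,c,C,m_0>0$ such that, for all $m\ge m_0$ and all $N\ge1$, there is an $(m,N)$ protocol with two devices having the following properties.*

*1) Its soundness error is at most $2^{-cm}$.*

*2) It accepts every $\delta$-honest pair of devices with probability at least $1-2^{-cm}$.*

*3) It uses at most $N/R+Cm$ epochs, and the referee runs in time polynomial in $N+m$.*

*Remark 1.* The devices must remain isolated from each other throughout the protocol. Honest devices need not store all their entanglement in advance: a source that distributes pairs and receives no messages is covered, because its emissions can be included in the initial state. We have not optimized the constants.

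*Remark 2.* The proof depends on the trine measurement being non-projective. The outcome of a projective measurement on half of a maximally entangled pair can be predicted perfectly from the unmeasured other half. The trine outcome can be predicted only with probability $2/3$. This is the origin of the rate $\log\frac32$.

The error in Theorem 1 is optimal up to the value of $c$.

**Theorem 2.** *Suppose that an $(m,N)$ protocol, with any number of devices, accepts some choice of devices with probability at least $1/2$. Then its soundness error is at least $2^{-m-2}$.*

*Proof:* If Eve's system is classical and, together with $Z$, determines the whole execution, then the distance in (1) equals

$$(1-2^{-N})\Pr[\text{accept}]\ge\tfrac12\Pr[\text{accept}]. \tag{5}$$

Eve samples an execution of the given devices on an independent seed $Z'$. She programs each device to repeat its sampled answers, and she keeps a copy. With probability at least $2^{-m-1}$, the sampled execution accepts and $Z=Z'$. The real execution then accepts too, and (5) applies. ∎

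## III. The Single-Device Case

The following standard observation shows that the number of devices in Theorem 1 cannot be reduced.

**Theorem 3.** *Suppose that an $(m,N)$ protocol with one device accepts some device with probability at least $1/2$. Then its soundness error is at least $1/4$.*

*Proof:* For every history of questions and answers and every next question, Eve independently draws an answer from the conditional distribution of the given device. She builds a device that follows this table, and she keeps a copy. The distribution of the transcript is unchanged, so (5) gives the claim. ∎

Hence the minimum number of devices for unbounded randomness expansion is exactly two.

## Appendix A: Proof of Theorem 1

Fix a rational $R'\in(R,\log\frac32)$. Since $d(1\|\frac23)=\log\frac32$, we can choose $\frac23<\lambda<\kappa<1$ with

$$d:=d(\kappa\|\lambda)>R' .$$

Let $c_0$ be given by Lemma 1. Fix a rational $\eta$ with $0<\eta<\min\{\frac14,(1-\kappa)c_0\}$, and set $\delta=\eta/2$.

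The notation $2^{-\Omega(n)}$ denotes a quantity bounded by $2^{-c'n}$ for all $n\ge n_0$. Once the parameters are fixed, $c'>0$ and $n_0$ depend only on $R$, and never on the devices or their dimensions.

### A. The Protocol

A *run* consists of $n$ epochs in which the same device is the generator. Each epoch is either a *test epoch*, with one of the twelve test pairs, or a *generation epoch*, with the pair $(0,\perp)$. On question $\perp$ the checker returns a blank. Note that the generator applies the same instrument on question $0$ in both kinds of epoch.

For a parameter $\gamma>0$, let $\pi$ give probability $1-\gamma$ to $(0,\perp)$ and $\gamma/12$ to each test pair. A run *passes* if at most $(\frac18+\eta)\gamma n$ of its tests are lost.

For a sequence $q$ of $n$ question pairs, let $K_a^q$ and $J_b^q$ be the products of the generator's and the checker's Kraus operators for the answer strings $a$ and $b$. The following lemma is proved in Appendix A-D.

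**Lemma 2.** *For every sufficiently small $\gamma>0$ there is $\theta>0$ such that the following holds for all $n$. There is a decomposition $K_a^q=L_a^q+H_a^q$, depending only on $q$ and the generator's instruments, such that*

$$\|L_a^q\|^2\le(n+1)^22^{-nd}, \tag{6}$$

$$\sum_aL_a^{q\dagger}L_a^q\le(n+1)^2I,\qquad\sum_aH_a^{q\dagger}H_a^q\le(n+1)^2I, \tag{7}$$

*and, for every checker and every vector $\chi$ in $\mathsf{ABE}$,*

$$\mathbb E_{q\sim\pi^n}\sum_{(a,b)\text{ passing}}\|(H_a^q\otimes J_b^q)\chi\|^2\le(n+1)2^{-\theta n}\|\chi\|^2 . \tag{8}$$

Fix an integer $G\ge2$ with $R'(1-1/G)>R$, and let $T=\lceil12G/R'\rceil$. Then fix a rational $\gamma\in(0,\frac14)$ small enough that Lemma 2 applies and

$$2T\big(h(2\gamma)+2\gamma\log12\big)\le1,\qquad\beta:=4\gamma T\log6<\frac{d-R'}2 . \tag{9}$$

In particular $\beta<1$. We identify $\mathbb F_{2^k}$ with $\{0,1\}^k$ through a basis over $\mathbb F_2$.

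A *block of size $n$* consists of $2T$ runs of $n$ epochs each. Alice is the generator in the first $T$ runs, and Bob in the last $T$. The block uses a $4n$-bit seed $z=(z',z'')$, where $z'$ and $z''$ have $2n$ bits each. The referee proceeds as follows.

1. *Synthesis of the questions.* As in the interval algorithm [19], he partitions $[0,1)$ into half-open intervals of lengths $\pi^{2Tn}(q)$, in lexicographic order. The *schedule* is the sequence $q$ whose interval contains $2^{-2n}z'$, with $z'$ read as an integer. It is *typical* if each test pair occurs at most $(1+\eta)\gamma n/12$ times in each run. He aborts if it is not typical.
2. *Testing.* He asks the scheduled questions, one epoch at a time. He aborts unless all $2T$ runs pass.
3. *Hashing.* Let $\ell=\lceil R'n\rceil$. In each run he encodes the generator's answer string $a$, with two bits per answer, as an element of $\mathbb F_{2^{2n}}$. He computes $f_{z''}(a)$, the first $\ell$ bits of the product $z''a$. Let $U$ be the concatenation of Alice's $T$ hashes, and $U'$ that of Bob's.

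The protocol consists of blocks of sizes $n_1<\dots<n_{k^*}$, defined backwards. The last size is $\max\{\lfloor m/4\rfloor,\lceil N/(2TR')\rceil\}$. We put $n_{k-1}=\lceil n_k/G\rceil$, and stop at the first value that is at most $m/4$. For large $m$ the sizes are distinct and $n_1\ge m/(4G)$, so

$$\sum_k2^{-\Omega(n_k)}=2^{-\Omega(m)}\quad\text{uniformly in }N. \tag{10}$$

The first block uses the first $4n_1$ bits of $Z$ as its seed. After block $k<k^*$, the referee reads the first $12n_{k+1}$ bits of $U$ and of $U'$ as vectors $r,s\in\mathbb F^3$, where $\mathbb F=\mathbb F_{2^{4n_{k+1}}}$. There are enough bits because $T\ell\ge12Gn_k\ge12n_{k+1}$. The seed of block $k+1$ is

$$z=r\cdot s=r_1s_1+r_2s_2+r_3s_3 .$$

After the last block he outputs the first $N$ bits of $(U,U')$.

The number of epochs is

$$2T\sum_kn_k\le\frac N{R'(1-1/G)}+O(m+\log N)\le\frac NR+Cm .$$

The schedule can be computed symbol by symbol with rational arithmetic, and the fields can be constructed deterministically in polynomial time [20]. This proves Statement 3).

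We record two consequences of (9). A typical schedule has at most $2\gamma n$ tests in each run, and each test has at most six pairs of answers. Hence:

**(F1)** For a typical schedule, the list of all test answers in a block takes at most $2^{\beta n}$ values.

There are at most $(2^{nh(2\gamma)}12^{2\gamma n})^{2T}\le2^n$ typical schedules. By the Chernoff bound, they carry all but $2^{-\Omega(n)}$ of the mass of $\pi^{2Tn}$. For uniform $z'$, each schedule $q$ has probability within $2^{-2n}$ of $\pi^{2Tn}(q)$. Hence:

**(F2)** For uniform $z'$, the law of the schedule is within $2^{-\Omega(n)}$ of $\pi^{2Tn}$ in total variation, and the schedule is atypical with probability $2^{-\Omega(n)}$.

### B. Soundness

We allow $\mathsf A$ and $\mathsf B$ to contain extra registers on which the devices do not act. Consider two ways of starting a block of size $n$. In both, $\chi$ is an arbitrary unit vector in $\mathsf{ABE}$.

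- In a *fresh start*, $z$ is uniform and the state is $\chi$. For uniformity of notation, we take $r,s$ to be constants and $V_r=W_s=I$.
- In a *recycled start*, $r$ and $s$ are independent and uniform on $\mathbb F_{2^{4n}}^3$, and $z=r\cdot s$. Given $(r,s)$, the state is $(V_r\otimes W_s)\chi$, where $V_r$ and $W_s$ are arbitrary unitaries on $\mathsf A$ and $\mathsf B$.

From now on, $a$ and $b$ denote all the answers of Alice and Bob in the block. Their Kraus operators, which depend on the schedule, are denoted by $K_a$ and $J_b$. Let $t=(t_A,t_B)$ be their answers in the test epochs, and write $a\sim t_A$ if $a$ agrees with $t_A$. Acceptance of the block depends only on $(z,t)$. Let $\mathcal T(z)$ be the set of accepted $t$, which is empty if the schedule is atypical.

The *record* of the block is $\omega=(r,s,z,t)$. Define

$$\psi_\omega=\sum_{a\sim t_A,\ b\sim t_B}\big(|a\rangle\otimes K_aV_r\big)\otimes\big(|b\rangle\otimes J_bW_s\big)\chi , \tag{11}$$

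where the register $|a\rangle$ is adjoined to $\mathsf A$ and $|b\rangle$ to $\mathsf B$. Given $z$, the strings $U$ and $U'$ are outcomes of projective measurements on these registers. Measuring $U,U'$ and then discarding the extra registers gives the true subnormalized state after the block, for the given $(r,s,z)$ and test answers $t$. Also, $\sum_t\|\psi_\omega\|^2=1$.

**Lemma 3.** *For every fresh or recycled start,*

$$\mathbb E_{r,s,z}\sum_{t\in\mathcal T(z)}\Big[\Delta(U|\mathsf{BE})_{\psi_\omega}+\Delta(U'|\mathsf{AE})_{\psi_\omega}\Big]\le2^{-\Omega(n)} .$$

We prove this lemma in Appendix A-E. To turn its conclusion into a recycled start for the next block, we use an argument of Jain, Pereszlényi, and Yao [16].

**Lemma 4.** *Let $\{P_r\}$ and $\{Q_s\}$ be projective measurements on $\mathsf A$ and $\mathsf B$, each with $M$ outcomes. For a vector $\psi$, put $\Delta_A=\Delta(r|\mathsf{BE})_\psi$ and $\Delta_B=\Delta(s|\mathsf{AE})_\psi$. There are unitaries $V_r$ on $\mathsf A$ and $W_s$ on $\mathsf B$ such that*

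$$\Big(\sum_{r,s}\big\|P_rQ_s\psi-M^{-1}V_rW_s\psi\big\|^2\Big)^{1/2}\le\sqrt{\Delta_A}+\sqrt{\Delta_B}.$$

*Proof:* Let $\phi,\phi'$ be vectors with marginals $\sigma,\sigma'$ on $\mathsf{BE}$. By Uhlmann's theorem [21], there is a unitary $V$ on $\mathsf A$ with

$$\|\phi-V\phi'\|^2=\operatorname{Tr}\sigma+\operatorname{Tr}\sigma'-2\|\sqrt\sigma\sqrt{\sigma'}\|_1\le\operatorname{Tr}(\sqrt\sigma-\sqrt{\sigma'})^2\le\|\sigma-\sigma'\|_1 .$$

The last step is the Powers–Størmer inequality [22]. Taking $\phi=P_r\psi$ and $\phi'=M^{-1/2}\psi$, we get

$$\sum_r\|P_r\psi-M^{-1/2}V_r\psi\|^2\le\Delta_A .$$

We obtain $W_s$ in the same way. Operators on $\mathsf A$ commute with operators on $\mathsf B$, so

$$P_rQ_s\psi-M^{-1}V_rW_s\psi=Q_s\big(P_r-M^{-1/2}V_r\big)\psi+M^{-1/2}V_r\big(Q_s-M^{-1/2}W_s\big)\psi .$$

Summed over $(r,s)$, the squared norms of the two terms are at most $\Delta_A$ and $\Delta_B$. ∎

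Block $k$ acts as a trace-nonincreasing completely positive map $\Phi_k$ on the earlier records, the current $(r,s,z)$, the devices, and Eve. It keeps only the accepting outcomes and appends the new record. Call a subnormalized state *ideal* if, conditionally on the earlier records, it is a fresh or recycled start with the extra registers discarded. The initial state is ideal.

Apply $\Phi_k$, with $k<k^*$, to an ideal state, and condition on the earlier records. For each accepted $\omega$, apply Lemma 4 to $\psi_\omega$ and the measurements giving the next pair $(r,s)$. These are prefixes of $U$ and $U'$, so

$$\Delta_A\le\Delta(U|\mathsf{BE})_{\psi_\omega},\qquad\Delta_B\le\Delta(U'|\mathsf{AE})_{\psi_\omega}.$$

The vectors $M^{-1}V_rW_s\psi_\omega$ describe a recycled start of total weight $\|\psi_\omega\|^2$. By (2) and the Cauchy–Schwarz inequality, substituting them for $P_rQ_s\psi_\omega$ changes the state by at most $2\|\psi_\omega\|(\sqrt{\Delta_A}+\sqrt{\Delta_B})$ in trace norm.

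Now sum over $t$, average, and use Cauchy–Schwarz and Lemma 3. We find that $\Phi_k$ maps every ideal state to within $2^{-\Omega(n_k)}$ of an ideal state. Thus there are ideal states $\sigma_1,\dots,\sigma_{k^*}$, with $\sigma_1$ the true initial state, such that

$$\|\Phi_k(\sigma_k)-\sigma_{k+1}\|_1\le2^{-\Omega(n_k)}\qquad(k<k^*). \tag{12}$$

Consider the last block, started from $\sigma_{k^*}$. For each $\psi_\omega$, replacing $U$ by an independent uniform string changes the state of $(U,U',\mathsf E)$ by at most $\Delta(U|\mathsf{BE})_{\psi_\omega}$. Replacing $U'$ as well changes it by at most a further $\Delta(U'|\mathsf{AE})_{\psi_\omega}$. Lemma 3 bounds the total by $2^{-\Omega(n_{k^*})}$.

The maps $\Phi_k$ do not increase trace distances. By (10) and (12), the true accepted state of $O$, the records, and $\mathsf E$ is therefore within $2^{-\Omega(m)}$ of a state in which $O$ is uniform and independent of the rest. Replacing the marginal of the rest by the true marginal at most doubles the distance. The first record contains all the bits of $Z$ that were used, and the other bits are independent of everything. This proves Statement 1).

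### C. Completeness

Let the devices be $\delta$-honest. We first bound the probability of an atypical schedule.

Let $e_k(\sigma)$ be the probability that, starting from $\sigma$ at block $k$, the referee meets an atypical schedule in that block or a later one. Put $e_{k^*+1}=0$. Since $e_k$ is the probability of an event, $|e_k(\sigma)-e_k(\sigma')|\le\|\sigma-\sigma'\|_1$.

In a fresh start $z$ is uniform. In a recycled start it is uniform given any $r\ne0$. So (F2) and (12) give

$$e_k(\sigma_k)\le2^{-\Omega(n_k)}+e_{k+1}(\sigma_{k+1}).$$

By (10), $e_1(\sigma_1)\le2^{-\Omega(m)}$.

Now consider a block of size $n$ in the true execution. Condition on the seed and all earlier answers, and suppose that the schedule is typical. In each run, the conditional losing probabilities sum to at most

$$(1+\eta)\gamma n\Big(\frac18+\frac\eta2\Big)\le\Big(\frac18+\frac{3\eta}4\Big)\gamma n .$$

The run has at most $2\gamma n$ tests. By the Azuma–Hoeffding inequality, it fails with probability at most $\exp(-\eta^2\gamma n/64)$. A union bound over runs and blocks, together with (10), proves Statement 2).

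### D. Proof of Lemma 2

Let $\Pi_i$ be the projector that Lemma 1 assigns to the generator's instruments in epoch $i$. Fix $q$, and omit it from the notation. In the product $K_a$, multiply the factor of each generation epoch $i$ on the right by

$$\zeta\Pi_i+I-\Pi_i,\qquad\zeta\in\mathbb C .$$

This gives an operator polynomial $K_a(\zeta)=\sum_{j=0}^n\zeta^jC_{a,j}$ with $K_a(1)=K_a$. Define

$$L_a=\sum_{j\ge\kappa n}C_{a,j},\qquad H_a=\sum_{j<\kappa n}C_{a,j}.$$

The three bounds come from evaluating this polynomial on three circles.

*Proof of (6).* Let $|\zeta|^2=\mu\ge1$. If $K$ is a Kraus operator for question $0$ in epoch $i$, then Statement 1) of Lemma 1 gives

$$\|K(\zeta\Pi_i+I-\Pi_i)\|^2=\|KK^\dagger+(\mu-1)K\Pi_iK^\dagger\|\le1+(\mu-1)\lambda .$$

The factors of test epochs are contractions. By Cauchy's estimate, for $j\ge\kappa n$,

$$\|C_{a,j}\|^2\le\mu^{-\kappa n}(1-\lambda+\lambda\mu)^n .$$

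At $\mu=\frac{\kappa(1-\lambda)}{\lambda(1-\kappa)}>1$, the right side equals $2^{-nd}$. The triangle inequality gives (6).

*Proof of (7).* If $|\zeta|=1$, the inserted factors are unitary, so $\sum_a|a\rangle\otimes K_a(\zeta)$ is an isometry. Each of its Fourier coefficients $\sum_a|a\rangle\otimes C_{a,j}$ is therefore a contraction. Summing at most $n+1$ of them gives (7).

*Proof of (8).* Let $|\zeta|^2=\mu':=1-\gamma^2c_0/(1-\gamma)$. As in [7], we weight transcripts exponentially in their score, here by a factor $1-\gamma$ for each lost test.

Consider one epoch, with questions drawn from $\pi$ and the modified operators applied to an arbitrary vector $\phi$. The expected weighted sum of the squared norms of the resulting vectors is

$$\|\phi\|^2-\gamma^2c_0\langle\phi,\Pi_i\phi\rangle-\gamma^2\langle\phi,\Lambda_i\phi\rangle\ \le\ \Big(1-\gamma^2\big(\tfrac18+c_0\big)\Big)\|\phi\|^2 .$$

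Here $\Lambda_i$ is the operator (3) for epoch $i$. The second term comes from the generation pair and the third from the test pairs. The inequality is Statement 2) of Lemma 1.

Since this holds for every $\phi$, it can be iterated over the $n$ epochs. Each passing transcript has weight at least $(1-\gamma)^{(1/8+\eta)\gamma n}$, so

$$\mathbb E_q\sum_{(a,b)\text{ passing}}\|(K_a(\zeta)\otimes J_b)\chi\|^2\le(1-\gamma)^{-(1/8+\eta)\gamma n}\,e^{-\gamma^2(1/8+c_0)n}\|\chi\|^2 . \tag{13}$$

By Cauchy–Schwarz and Parseval's identity,

$$\begin{aligned}\|(H_a\otimes J_b)\chi\|^2&\le(n+1)\,\mu'^{-\kappa n}\sum_j\mu'^{\,j}\|(C_{a,j}\otimes J_b)\chi\|^2\\&=(n+1)\,\mu'^{-\kappa n}\ \mathbb E_\zeta\|(K_a(\zeta)\otimes J_b)\chi\|^2,\end{aligned}$$

where $\zeta$ is uniform on the circle $|\zeta|^2=\mu'$. Combine this with (13) and the inequality $-\ln(1-x)\le x/(1-x)$. The left side of (8) is then at most

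$$(n+1)\exp\Big(\gamma^2n\Big[\frac{1/8+\eta}{1-\gamma}+\frac{\kappa c_0}{1-2\gamma}-\frac18-c_0\Big]\Big)\|\chi\|^2 .$$

As $\gamma\to0$, the bracket tends to $\eta-(1-\kappa)c_0<0$. This proves (8). ∎

### E. Proof of Lemma 3

We use the leftover hash lemma with quantum side information, in the following form.

**Lemma 5** [23, Sec. 5.5]. *Let $0\le\tau_a\le\sigma$ for all $a$ in a finite set. Let $f$ be a random map from this set to $\{0,1\}^\ell$, with $\Pr[f(a)=f(a')]\le2^{-\ell}$ whenever $a\ne a'$. Then*

$$\mathbb E_f\sum_u\Big\|\sum_a\big(1\{f(a)=u\}-2^{-\ell}\big)\tau_a\Big\|_1\le\Big(2^\ell\operatorname{Tr}\sigma\sum_a\operatorname{Tr}\tau_a\Big)^{1/2}.$$

For uniform $z''$, the map $f_{z''}$ satisfies the hypothesis, since $z''(a-a')$ is uniform when $a\ne a'$.

We bound the term $\Delta(U|\mathsf{BE})$. The other term is bounded by the same argument, with the devices exchanged and with the runs $T+1,\dots,2T$.

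Write $a=(a_1,\dots,a_{2T})$, where $a_j$ is Alice's answer string in run $j$, so that $K_a=K_{a_{2T}}\cdots K_{a_1}$. Let $P_{a_{<j}}$ project her answer register onto given answers in the runs before $j$. Let $P_{a_{<j},u}$ require in addition that $f_{z''}(a_j)=u$. Put

$$\Delta_j(\phi)=\sum_{a_{<j},u}\Big\|\operatorname{Tr}_{\mathsf A}(P_{a_{<j},u}\phi\phi^\dagger)-2^{-\ell}\operatorname{Tr}_{\mathsf A}(P_{a_{<j}}\phi\phi^\dagger)\Big\|_1 .$$

The first $j-1$ hashes are functions of $a_{<j}$. Replacing the hashes by uniform strings one at a time, from the last to the first, gives

$$\Delta(U|\mathsf{BE})_{\psi_\omega}\le\sum_{j=1}^T\Delta_j(\psi_\omega). \tag{14}$$

Fix $j\le T$. Let $K_a^L$ and $K_a^H$ be obtained from $K_a$ by replacing the factor $K_{a_j}$ with $L_{a_j}$ and $H_{a_j}$, respectively. Using them in (11) splits $\psi_\omega$ as $\psi_\omega^L+\psi_\omega^H$. We show that $\psi_\omega^H$ is small and that hashing succeeds on $\psi_\omega^L$.

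*Step 1: The vector $\psi^H_\omega$ under independent questions.* For every triple $(r,s,z)$, whether or not $z=r\cdot s$, define

$$F(r,s,z)=\sum_{t\in\mathcal T(z)}\|\psi^H_{(r,s,z,t)}\|^2 .$$

By (7), $0\le F\le(n+1)^2$. Moreover, $F$ depends on $z$ only through the schedule.

Fix $(r,s)$ and let $z$ be uniform. By (F2), we may draw the schedule from $\pi^{2Tn}$ at a cost of $2^{-\Omega(n)}$. Next, drop all acceptance conditions except that run $j$ passes. The operators of the later runs then sum to the identity. The vectors produced by the earlier runs have total squared norm one and do not depend on the questions of run $j$. Hence (8) gives

$$\mathbb E_{z\text{ uniform}}\,F(r,s,z)\le2^{-\Omega(n)}\quad\text{for all }r,s. \tag{15}$$

*Step 2: The vector $\psi^H_\omega$ under recycled questions.* We can write

$$F(r,s,z)=\sum_{t\in\mathcal T(z)}\langle v_{r,z,t},w_{s,z,t}\rangle,$$

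where

$$v_{r,z,t}=\sum_{a\sim t_A}V_r^\dagger K_a^{H\dagger}K_a^HV_r\,\chi,\qquad w_{s,z,t}=\sum_{b\sim t_B}W_s^\dagger J_b^\dagger J_bW_s\,\chi .$$

The first vector does not depend on $s$, because the decomposition in Lemma 2 does not depend on the state. Its norm is at most $(n+1)^2$ by (7). The second does not depend on $r$ and has norm at most one.

Let $\xi:\mathbb F\to\{\pm1\}$ be a nontrivial additive character of $\mathbb F=\mathbb F_{2^{4n}}$. Expanding the indicator of $r\cdot s=z$ in characters gives

$$\mathbb E_{r,s}F(r,s,r\cdot s)=\sum_{\alpha\in\mathbb F}\ \mathbb E_{z\text{ uniform}}\ \xi(\alpha z)\ \mathbb E_{r,s}\big[\xi(\alpha\,r\cdot s)F(r,s,z)\big]. \tag{16}$$

The term $\alpha=0$ is bounded by (15). For $\alpha\ne0$, the matrix $(\xi(\alpha\,r\cdot s))_{r,s}$ has order $|\mathbb F|^3$ and orthogonal rows, so its operator norm is $|\mathbb F|^{3/2}$. Applying this to each coordinate of the vectors and using Cauchy–Schwarz, we get

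$$\big|\mathbb E_{r,s}\,\xi(\alpha\,r\cdot s)\langle v_{r,z,t},w_{s,z,t}\rangle\big|\le|\mathbb F|^{-3/2}(n+1)^2 .$$

By (F1), the terms with $\alpha\ne0$ in (16) contribute at most

$$|\mathbb F|\cdot2^{\beta n}\cdot|\mathbb F|^{-3/2}(n+1)^2=(n+1)^22^{(\beta-2)n}.$$

Together with (15), this shows that for both kinds of start

$$\mathbb E_{r,s,z}\sum_{t\in\mathcal T(z)}\|\psi^H_\omega\|^2\le2^{-\Omega(n)} . \tag{17}$$

*Step 3: Hashing on $\psi^L_\omega$.* Fix $r$ and a value of $z'$ with a typical schedule. Define the following operators on $\mathsf{BE}$, in which none of Bob's operations, including $W_s$, has yet been applied:

$$\tau_{t_A,a_{\le j}}=\sum_{a_{>j}:\ a\sim t_A}\operatorname{Tr}_{\mathsf A}\big(K_a^LV_r\chi\chi^\dagger V_r^\dagger K_a^{L\dagger}\big).$$

They depend on neither $s$ nor $z''$. Let $\hat J_{t_B}=\sum_{b\sim t_B}|b\rangle\otimes J_bW_s$. The part of $\psi_\omega^L$ with answers $a_{\le j}$ has marginal $\hat J_{t_B}\tau_{t_A,a_{\le j}}\hat J_{t_B}^\dagger$ on $\mathsf{BE}$.

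Since $\sum_{t_B}\hat J_{t_B}^\dagger\hat J_{t_B}=I$, every Hermitian $X$ satisfies $\sum_{t_B}\|\hat J_{t_B}X\hat J_{t_B}^\dagger\|_1\le\|X\|_1$. Therefore, for every $s$,

$$\sum_{t\in\mathcal T(z)}\Delta_j(\psi_\omega^L)\le\Gamma(r,z):=\sum_{t_A,a_{<j},u}\Big\|\sum_{a_j}\big(1\{f_{z''}(a_j)=u\}-2^{-\ell}\big)\tau_{t_A,a_{\le j}}\Big\|_1 . \tag{18}$$

We put $\Gamma(r,z)=0$ when the schedule is atypical.

Let $\phi=K_{a_{j-1}}\cdots K_{a_1}V_r\chi$ and $\rho_{a_{<j}}=\operatorname{Tr}_{\mathsf A}(\phi\phi^\dagger)$. The traces of the $\rho_{a_{<j}}$ sum to one. We have $\tau_{t_A,a_{\le j}}=\operatorname{Tr}_{\mathsf A}(Y\phi\phi^\dagger)$ for an operator $Y$ on $\mathsf A$ with $0\le Y\le L_{a_j}^\dagger L_{a_j}$. Summed over $t_A$, these operators $Y$ give $L_{a_j}^\dagger L_{a_j}$. So (6) and (7) yield

$$\tau_{t_A,a_{\le j}}\le(n+1)^22^{-nd}\rho_{a_{<j}},\qquad\sum_{t_A,a_j}\operatorname{Tr}\tau_{t_A,a_{\le j}}\le(n+1)^2\operatorname{Tr}\rho_{a_{<j}} .$$

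In particular $\Gamma\le2(n+1)^2$. Apply Lemma 5 for each $(t_A,a_{<j})$ and sum. By (F1) and (9),

$$\mathbb E_{z''\text{ uniform}}\,\Gamma(r,z)\le(n+1)^2\,2^{\beta n+(\ell-nd)/2}\le2^{-\Omega(n)} .$$

In a fresh start $z$ is uniform. In a recycled start it is uniform given any $r\ne0$, and $\Pr[r=0]=2^{-12n}$. Since $\Gamma$ does not depend on $s$, (18) gives in both cases

$$\mathbb E_{r,s,z}\sum_{t\in\mathcal T(z)}\Delta_j(\psi_\omega^L)\le2^{-\Omega(n)} . \tag{19}$$

*Step 4: Combining the bounds.* By the triangle inequality and the contractivity of the trace norm,

$$|\Delta_j(\phi)-\Delta_j(\phi')|\le2\|\phi\phi^\dagger-\phi'\phi'^\dagger\|_1$$

for all vectors $\phi,\phi'$. Hence, by (2),

$$\Delta_j(\psi_\omega)\le\Delta_j(\psi_\omega^L)+2\|\psi_\omega^H\|\big(2\|\psi_\omega\|+\|\psi_\omega^H\|\big).$$

Sum over $t\in\mathcal T(z)$ and take the expectation. By (17), (19), and Cauchy–Schwarz, the result is at most $2^{-\Omega(n)}$. Since $T$ is a constant, (14) proves Lemma 3. This completes the proof of Theorem 1. ∎
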